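\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LE}{LE}

\title{From Pinned Elastic Media to the Random Periodic Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pinning force correlator $\Delta(w)$ of a $d$-dimensional elastic medium in periodic disorder, held by springs of strength $m^2$. The functional renormalization group predicts that for $d<4$ this function has order $m^{4-d}$ and the cusped shape $\frac16-w(1-w)$. We prove both predictions for the ground state in a piecewise parabolic potential of any strength, together with the logarithmic correction in $d=4$. The upper bound of order $m^{4-d}$ is proved for every periodic potential and at every temperature. For the solid-on-solid model on a random substrate in $d=3$, we also obtain the predicted avalanche exponent $4/3$. The proofs combine a measure-preserving correspondence between the disorder and marked spanning forests with a quadrangle inequality for the free energy.
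\end{abstract}

\maketitle

\section{Introduction}
Charge density waves, vortex lattices and crystal surfaces on rough substrates are all described by an elastic field in a random potential that is periodic in the field \cite{GL95,Wie22}. Below four dimensions, arbitrarily weak disorder creates many metastable states, and ordinary perturbation theory gives wrong answers. The accepted replacement is the \textit{functional renormalization group} (FRG) of Fisher \cite{Fis86}. Its coupling constant is a whole function, the correlator $\Delta(w)$ of the pinning force. Le Doussal \cite{LeD06} showed how to define this function without perturbation theory: attach the medium to springs of strength $m^2$, move their common center $w$, and record the covariance of the total force.

For periodic disorder at zero temperature and $d<4$, the FRG predicts that as $m\to0$,
\begin{equation}\label{eq_prediction}
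\Delta(w)\approx \mathrm{const}\cdot m^{4-d}\Big(\frac16-w(1-w)\Big),\qquad 0\le w\le 1.
\end{equation}
In $d=4$ the factor $m^{4-d}$ should become $1/\log(1/m)$. This is the \textit{random periodic fixed point} \cite{GL95}. It is derived by an expansion in $4-d$. The parabolic shape survives at higher orders and is expected to be exact \cite{LWC04,Wie22}, and it has been tested numerically in $d=2,3$ \cite{MLW07}. The cusp of $\Delta$ at the integers is attributed to avalanches, the jumps of the ground state as $w$ moves. Their sizes are expected to follow a power law with exponent $\tau=2-2/d$. This value goes back to Narayan and Fisher \cite{NF93}; see \cite{LMW09} for its use in ground states.

The rigorous literature concerns other observables. Dembin, Elboim, Hadas and Peled \cite{DEHP24} bound the ground state in a box of side $L$ by $L^{(4-d)/4}$ for $d\le3$, for a class of disorders that includes periodic ones. In the usual scaling $\Delta(0)\approx m^{4-d-2\zeta}$, this corresponds to $\zeta\le(4-d)/4$, whereas \eqref{eq_prediction} has $\zeta=0$. Garban and Sep\'ulveda \cite{GS20} prove logarithmic fluctuations at high temperature in $d=2$. Ben Arous and Kivimae \cite{BK26} treat elastic media with a diverging number of components. We know of no proof of the order or of the shape in \eqref{eq_prediction} for $d=2$ or $d=3$, where the expansion has no small parameter.

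In this paper we prove both for the piecewise parabolic potential, and we prove the upper bound for all potentials. Our argument resembles Zhang's proof that the log-gamma polymer converges to the directed landscape \cite{Zha25}, which builds on \cite{DOV22,Wu23}. That proof has two ingredients. The geometric RSK correspondence replaces the environment by an ensemble with an explicit law, without changing the free energies of interest. A quadrangle inequality then controls what the correspondence does not give directly. Ours has a counterpart of each ingredient; no theorem of \cite{Zha25} is applied. The first is a correspondence that sends the disorder to a marked spanning forest, from which the ground state can be read for all $w$ at once. The second is a quadrangle inequality for the free energy. It bounds a four-index covariance from below. That covariance is symmetric in its indices, so we may choose the best pairing, and this produces the exponent $4-d$.

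Several ideas come from elsewhere. Tilings of zonotopes and of Voronoi cells of graph lattices by spanning trees are classical \cite{She74,dJS18}, and our sign rule inside a tree is the one used in \cite{BBY19}. The rule between trees comes from the relation between parametric minimum cuts and total variation minimization \cite{Hoc01,Cha05}. The invariance of the disorder under shifts is the statistical tilt symmetry of \cite{SVBO88}. Finally, \emph{driven} charge density waves have been related to sandpiles and to loop-erased walks \cite{NM94,FLW08}. Our results concern the ground state, for which the FRG equations are different.

\subsection{Periodic elastic medium}
Fix $d\ge1$, a mass $0<m\le\frac14$ and an integer $L\ge 1/m$. Let $\Lambda=(\Z/L\Z)^d$ and $N=L^d$. Define
\[
(K\phi)_x=m^2\phi_x+\sum_{y\sim x}(\phi_x-\phi_y),\qquad G=K^{-1},\qquad B=\sum_{x\in\Lambda}G_{0x}^2 .
\]
The entries of $G$ are positive and its row sums equal $m^{-2}$. By Fourier transform,
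\begin{equation}\label{eq_bubble}
B\asymp m^{d-4}\quad(d\le3),\qquad B\asymp\log(1/m)\quad(d=4),\qquad B\asymp1\quad(d\ge5).
\end{equation}

\begin{define}[Pinning potential]
A pinning potential is a continuous $1$-periodic function $V:\R\to\R$, or the function $V_\infty$ that equals $0$ on $\Z$ and $+\infty$ elsewhere. The parabolic potential of strength $\lambda\in(0,\infty)$ is $V_\lambda(y)=\frac\lambda2\dist(y,\Z)^2$.
\end{define}

A cosine potential gives the random-phase sine-Gordon model. The potential $V_\infty$ gives the solid-on-solid model on a random substrate, as in \cite{SKSR09}.

\begin{define}[Force and force correlator]
Let $\{\xi_x\}_{x\in\Lambda}$ be independent and uniform on $[0,1)$. For $w\in\R$ and $\phi\in\R^\Lambda$, let
\begin{equation}
H_w(\phi)=\frac12\sum_{x\sim y}(\phi_x-\phi_y)^2+\frac{m^2}{2}\sum_x(\phi_x-w)^2+\sum_xV(\phi_x-\xi_x),
\end{equation}
where each edge is counted once. For $0<\beta<\infty$, let $\phi(w)$ be the mean of the probability measure proportional to $e^{-\beta H_w(\phi)}d\phi$. When $V=V_\infty$, $d\phi$ is counting measure on $\xi+\Z^\Lambda$. For $\beta=\infty$, let $\phi(w)$ be the minimizer of $H_w$. The force and its correlator are
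\begin{equation}
f(w)=m^2\sum_x\big(\phi_x(w)-w\big),\qquad \Delta(w)=\frac1N\,\E\big[f(0)f(w)\big].
\end{equation}
\end{define}

We will see in Section \ref{sec_free} that the minimizer is almost surely unique for each $w$, that $\E f(w)=0$, and that $\Delta$ is continuous, even and $1$-periodic.

\subsection{Main Results}

\begin{thm}[Random periodic fixed point]\label{thm_fixed}
Let $d\ge1$, $\beta=\infty$ and $V=V_\lambda$ with $\lambda\in(0,\infty]$. Then
\begin{equation}\label{eq_parabola}
\Delta(w)=\frac A2\Big(\frac16-w(1-w)\Big),\qquad 0\le w\le1,
\end{equation}
where the amplitude $A=A(d,L,m,\lambda)$ satisfies
\begin{equation}\label{eq_amplitude}
\frac{1}{32\,(B+\lambda^{-2})}\le A\le\frac{C}{B}.
\end{equation}
In particular, as soon as $B\ge\lambda^{-2}$, we have $A\asymp m^{4-d}$ for $d\le3$ and $A\asymp1/\log(1/m)$ for $d=4$, with constants that depend only on $d$.
\end{thm}

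For finite $\lambda$, the bare force $V_\lambda'$ has the correlator \eqref{eq_parabola} with $A=\lambda^2$. The theorem thus says that the exact flow in $m$ preserves the shape, and for $d\le 4$ drives the amplitude to an order that does not depend on $\lambda$.

\begin{thm}[General potentials]\label{thm_general}
\leavevmode
\begin{enumerate}
\item Let $V$ be any pinning potential and let $\beta\in(0,\infty]$. Then $|\Delta(w)|\le\Delta(0)$ and
\begin{equation}
\Delta(0)\le C\,m^{4-d}\quad(d\le3),\qquad \Delta(0)\le C\,\frac{\log\log(1/m)}{\log(1/m)}\quad(d=4).
\end{equation}
Moreover, $\Delta''\le Cm^{4-d}$ as a distribution. The constant $C$ depends only on $d$.
\item Let $V\in C^2$ be nonconstant and let $\beta=\infty$. Then $\Delta(0)\ge c_V\,m^2/G_{00}$, where $c_V>0$ depends only on $V$ and $d$. This lower bound has order $m^3$ for $d=1$ and $m^2/\log(1/m)$ for $d=2$.
\end{enumerate}
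\end{thm}

For $V=V_\lambda$, the \emph{well} of a site $x$ is the integer nearest to $\phi_x(w)-\xi_x$. An \emph{avalanche} is the set of sites that change well at one value of $w$.

\begin{thm}[Avalanches]\label{thm_avalanche}
Let $\beta=\infty$ and $V=V_\lambda$ with $\lambda\in(0,\infty]$.
\begin{enumerate}
\item Almost surely, as $w$ runs through $(0,1)$, each site changes well exactly once and moves to the next well. The avalanches have the law of the vertex sets of the trees of the massive spanning forest of Definition \ref{def_forest}. Given the avalanches, the values of $w$ at which they occur are independent and uniform.
\item Let $d=3$ and $\lambda=\infty$. Let $\mathcal N(S)$ be the expected number of these avalanches with at least $S$ sites, divided by $N$. If $S\ge2$ and $S\log^3S\le c\,m^{-3}$, then
\begin{equation}
c\,m^2S^{-1/3}(\log S)^{-1}\le\mathcal N(S)\le C\,m^2S^{-1/3}(\log S)^2 .
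\end{equation}
\end{enumerate}
\end{thm}

The exponent $\tau$ is defined by $\mathcal N(S)\propto S^{1-\tau}$, so part (2) gives $\tau=4/3$.

\begin{rmk}
We do not prove that $m^{d-4}A$ converges, nor that the parabola attracts the correlators of other potentials. For general potentials our two bounds have the same exponent only when $d\le2$ and $\beta=\infty$.
\end{rmk}

\subsection{The massive spanning forest}\label{sec_forest}
For $\lambda\in(0,\infty]$ let $Q=(G+\lambda^{-1})^{-1}$. Thus $Q=K$ if $\lambda=\infty$, and $Q=\lambda-\lambda^2(\lambda+K)^{-1}$ otherwise. In both cases $Q$ is symmetric and translation invariant, its off-diagonal entries are nonpositive, and its row sums equal $\mu=(m^{-2}+\lambda^{-1})^{-1}$.

Let $E$ be the set of pairs $e=\{x,y\}$ of distinct sites with $c_e:=-Q_{xy}>0$. Give each pair a reference orientation, and set $\nabla v(e)=v_y-v_x$ if $e$ points from $x$ to $y$. With $\nabla^*$ the adjoint of $\nabla$,
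\begin{equation}\label{eq_Q}
Qv=\nabla^*(c\,\nabla v)+\mu v .
\end{equation}

\begin{define}\label{def_forest}
A spanning forest is a subset $\FF\subset E$ without cycles. Its trees are the components of $(\Lambda,\FF)$, and $T_x$ is the tree containing $x$. The massive spanning forest has law
\begin{equation}\label{eq_forest}
\PP(\FF)=\frac1{\det Q}\prod_{e\in\FF}c_e\prod_{T}\mu|T|,
\end{equation}
where $T$ runs over the trees and $|T|$ is the number of vertices of $T$.
\end{define}

Add a vertex $\dagger$, joined to each site by an edge of conductance $\mu$. By the matrix-tree theorem, \eqref{eq_forest} is the law of the restriction to $E$ of the weighted spanning tree of this network. In particular it is a probability measure. Each tree of $\FF$ is attached to $\dagger$ at one site, its \emph{root}, which is uniform in the tree given $\FF$.

We use two standard facts about weighted spanning trees of finite networks; see \cite[Chapter 4]{LP16}.
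\begin{itemize}
\item Wilson's algorithm \cite{Wil96}. The path from $x$ to $\dagger$ is the loop erasure $\LE(X)$ of the network random walk $X$ run from $x$ to $\dagger$. Given this path, the remaining edges form the weighted spanning tree of the network in which the path is glued to $\dagger$. We say that a walk \emph{dies} when it reaches $\dagger$, and we do not count $\dagger$ in its range.
\item Monotonicity \cite{FM92}. Gluing vertices together makes the spanning tree stochastically smaller as a set of edges.
\end{itemize}

\subsection{Organization of the paper}
Section 2 constructs the forest correspondence. Section 3 derives estimates on the correlator from the quadrangle inequality. Section 4 proves Theorem \ref{thm_general}, and Section 5 proves Theorems \ref{thm_fixed} and \ref{thm_avalanche}. Section 6 proves a deterministic inequality that is needed in four dimensions.

\subsection{Notations}
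The letters $c,C$ without subscripts denote positive constants that depend only on $d$, except in products such as $c\,\nabla v$ and $cJ$, where $c$ is the conductance. We write $a\asymp b$ if $cb\le a\le Cb$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the Euclidean structure, and $|x|$ is the sup-distance from $x$ to $0$ in $\Lambda$. The constant vector is $\one$, and $\one_T$ is the indicator of $T$.

\section{Forest correspondence: invariance of the ground state}

\subsection{Free energy}\label{sec_free}
The substitution $y=\phi-\xi$, $t=w\one-\xi$ turns $H_w(\phi)$ into
\[
\mathcal H(y,t)=\frac12\langle y-t,K(y-t)\rangle+\sum_xV(y_x).
\]

\begin{define}
The free energy is the function on $\R^\Lambda$ given by
\[
F(t)=\beta^{-1}\log\int e^{-\beta\mathcal H(y,t)}dy\quad(\beta<\infty),\qquad F(t)=-\min_y\mathcal H(y,t)\quad(\beta=\infty).
\]
We write $\partial_x=\partial/\partial t_x$ and $\partial=\sum_x\partial_x$.
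\end{define}

The function $F$ is $\Z^\Lambda$-periodic, and $F(t)+\frac12\langle t,Kt\rangle$ is convex. Hence $F$ is Lipschitz and differentiable almost everywhere. When $\beta=\infty$, the minimizer is unique at every point of differentiability. At such points, for any $\beta$, the vector $u=\phi(w)-w\one$ satisfies
\begin{equation}\label{eq_gradient}
\partial_xF(t)=(Ku)_x,\qquad f(w)=\partial F(t).
\end{equation}
Since $t$ is uniform on the torus $\R^\Lambda/\Z^\Lambda$, we get $\E f(w)=0$ and
\begin{equation}\label{eq_Delta}
\Delta(w)=\frac1N\,\E\big[\partial F(t)\,\partial F(t+w\one)\big].
\end{equation}
Thus $\Delta$ is continuous, even and $1$-periodic, has mean zero, and satisfies $|\Delta|\le\Delta(0)$.

In the rest of this section, $\beta=\infty$ and $V=V_\lambda$. For finite $\lambda$, write $V_\lambda(y_x)=\min_{q_x\in\Z}\frac\lambda2(y_x-q_x)^2$ and minimize over $y$ first. This gives
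\begin{equation}\label{eq_wells}
F(t)=-\min_{q\in\Z^\Lambda}\frac12\langle q-t,Q(q-t)\rangle ,
\end{equation}
which also holds for $\lambda=\infty$. The minimizer $q$ is the vector of wells. When it is unique, $\partial F(t)=\langle\one,Q(q-t)\rangle$.

\subsection{Invariance of the ground state}
Number the edges $e_1,e_2,\dots$ and put $\omega(e_i)=2^i$. Let $\FF$ be a spanning forest, and let $e\notin\FF$ have both ends in one tree. Denote by $\mathcal C_e\in\{0,\pm1\}^E$ the unit flow around the cycle of $\FF\cup\{e\}$, normalized by $\mathcal C_e(e)=1$. Note that $\langle\omega,\mathcal C_e\rangle\ne0$. Let $\sigma$ be the $1$-periodic function with $\sigma(w)=\frac12-w$ on $(0,1)$.

\begin{define}\label{def_marked}
A marked forest consists of a spanning forest $\FF$, a number $j_e\in(-\frac12,\frac12)$ for each $e\in\FF$, and distinct times $w_T\in(0,1)$, one for each tree. For $w$ not congruent to any $w_T$ modulo $1$, set $s_x(w)=\sigma(w-w_{T_x})$ and
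\[
J_e(w)=\begin{cases}
j_e & \text{if } e\in\FF,\\
\frac12\sgn\langle\omega,\mathcal C_e\rangle & \text{if $e\notin\FF$ has both ends in one tree},\\
\frac12\sgn\big(\nabla s(w)(e)\big) & \text{if $e$ joins two trees}.
\end{cases}
\]
Define $v(w)\in\R^\Lambda$ by
\begin{equation}\label{eq_v}
Qv(w)=\nabla^*\big(cJ(w)\big)+\mu s(w).
\end{equation}
The disorder of the marked forest is $\xi=v(0) \bmod 1\in[0,1)^\Lambda$.
\end{define}

\begin{thm}\label{thm_correspondence}
\leavevmode
\begin{enumerate}
\item Let $\xi$ be the disorder of a marked forest. For every $w$ as in Definition \ref{def_marked}, the unique minimizer in \eqref{eq_wells} at $t=w\one-\xi$ is $q(w)=v(w)+t$. The function $q$ is constant between the times $w_T+\Z$, and at these times it jumps by $\one_T$.
\item The map from marked forests to their disorders is injective. If $\FF$ has law \eqref{eq_forest} and the marks are independent and uniform given $\FF$, then $\xi$ is uniform on $[0,1)^\Lambda$.
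\end{enumerate}
\end{thm}

We prove the theorem with the help of two lemmas.

\begin{lemma}\label{lemma_minimal}
For every nonzero $n\in\Z^\Lambda$, the vector $v=v(w)$ satisfies $\langle v+n,Q(v+n)\rangle>\langle v,Qv\rangle$.
\end{lemma}

\begin{lemma}\label{lemma_injective}
A marked forest is determined by $v(0)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_correspondence}]
Between the times $w_T+\Z$, all coordinates of $s$ decrease at unit speed and $J$ does not change. Since $Q\one=\mu\one$, the vector $v(w)+w\one$ is constant there.

When $w$ crosses $w_T+\Z$, the value of $s$ on $T$ jumps from $-\frac12$ to $\frac12$. It was the smallest value of $s$ and becomes the largest. Hence $s$ jumps by $\one_T$ and $J$ jumps by $\nabla\one_T$. By \eqref{eq_Q} and \eqref{eq_v}, $v$ jumps by $\one_T$. As $q(0)=v(0)-\xi$ is an integer vector, so is every $q(w)$. By Lemma \ref{lemma_minimal} it is the unique minimizer. This proves (1).

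By (1), $\xi$ determines $v(0)$, so Lemma \ref{lemma_injective} gives injectivity. Now fix $\FF$ and the relative order of the times. On $T$ we have $s(0)=w_T-\frac12$. Hence the marks are mapped to $Qv(0)$ by an affine map. Its matrix has columns $c_e\nabla^*\delta_e$ for $e\in\FF$ and $\mu\one_T$ for the trees $T$, so it has one square block for each tree.

Within the block of $T$, the vectors $\nabla^*\delta_e$ together with one vector $\delta_x$ have determinant $\pm1$, as one sees by removing leaves. The sign does not depend on $x\in T$, since $\delta_x-\delta_y$ lies in the span of the vectors $\nabla^*\delta_e$. Replacing $\delta_x$ by $\one_T$ therefore gives determinant $\pm|T|$.

It follows that the map from the marks to $v(0)$ has Jacobian equal in absolute value to the right side of \eqref{eq_forest}. By injectivity, $\xi$ has density $1$ on the image of the correspondence. This image therefore has full measure in $[0,1)^\Lambda$, and $\xi$ is uniform.
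\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_minimal}]
By \eqref{eq_Q} and \eqref{eq_v}, the difference of the two sides equals
\[
\sum_ec_e\big(\nabla n(e)^2+2J_e\nabla n(e)\big)+\mu\sum_x\big(n_x^2+2s_xn_x\big).
\]
We have $|J_e|\le\frac12$ and $|s_x|<\frac12$, and every integer $k$ satisfies $k^2\ge|k|$. So all terms are nonnegative, and the term of a site with $n_x\neq0$ is positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_injective}]
Suppose that two marked forests give the same $v(0)$. Let $(s,J)$ and $(s',J')$ be their data at $w=0$. Then
\begin{equation}\label{eq_difference}
\nabla^*\big(c(J-J')\big)+\mu(s-s')=0 .
\end{equation}
On every edge, $J_e\nabla s(e)=\frac12|\nabla s(e)|\ge J'_e\nabla s(e)$, and the same holds with the two forests exchanged. Thus $(J_e-J_e')(\nabla s(e)-\nabla s'(e))\ge0$. Pairing \eqref{eq_difference} with $s-s'$ gives $s=s'$.

Since the times are distinct, the two forests define the same partition of $\Lambda$ and have the same times. Hence $J=J'$ on edges between trees, and $c(J-J')$ is a divergence-free flow supported inside the blocks of the partition. Such a flow is determined by its values off $\FF$:
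\[
c(J-J')=\sum_e c_e(J_e-J_e')\,\mathcal C_e ,
\]
where $e$ runs over the edges outside $\FF$ with both ends in one tree. Each coefficient is zero or has the sign of $\langle\omega,\mathcal C_e\rangle$. So $\langle\omega,c(J-J')\rangle>0$ unless $J=J'$. Exchanging the forests gives the opposite inequality, and therefore $J=J'$. Finally, $\FF=\{e:|J_e|<\frac12\}$ and $j_e=J_e$.
\end{proof}

Theorem \ref{thm_correspondence} contains Theorem \ref{thm_avalanche}(1). Summing \eqref{eq_v} over the sites gives a formula for the force.

\begin{cor}\label{cor_force}
Under the correspondence, $f(w)=\mu\sum_T|T|\,\sigma(w-w_T)$.
\end{cor}

\section{From free energy to the force correlator}
In this section $V$ and $\beta$ are arbitrary. The symbol $\E$ denotes the average over $t\in\R^\Lambda/\Z^\Lambda$.

\subsection{Monotonicity}
For $\eta\in\R^\Lambda$, let $\Psi(\eta)=F(G\eta)+\frac12\langle\eta,G\eta\rangle$.

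\begin{lemma}[Quadrangle inequality]\label{lemma_quadrangle}
The function $\Psi$ is convex. For all $\eta\in\R^\Lambda$ and $\alpha,\alpha'\in[0,\infty)^\Lambda$,
\begin{equation}
\Psi(\eta+\alpha+\alpha')+\Psi(\eta)\ge\Psi(\eta+\alpha)+\Psi(\eta+\alpha').
\end{equation}
\end{lemma}

\begin{proof}
For $\beta<\infty$,
\[
\Psi(\eta)=\beta^{-1}\log\int\exp\Big(\beta\langle\eta,y\rangle-\frac\beta2\langle y,Ky\rangle-\beta\sum_xV(y_x)\Big)dy .
\]
Its Hessian is $\beta$ times the covariance matrix of $y$, so it is positive semidefinite. Its entries are nonnegative by the FKG inequality, because the off-diagonal entries of $K$ are nonpositive. This proves both claims. They pass to the pointwise limit $\beta\to\infty$.
\end{proof}

Convolving $F$ with a smooth, compactly supported probability density replaces $\Psi$ by an average of its translates plus an affine function. This preserves Lemma \ref{lemma_quadrangle}. As the density shrinks to a point, the Fourier coefficients of $F$ converge, and the correlator \eqref{eq_Delta} converges uniformly. The two propositions below use only periodicity and Lemma \ref{lemma_quadrangle}, and their conclusions pass to this limit, by Fatou's lemma in the second case. We may therefore assume in their proofs that $F$ is smooth.

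Define
\[
D_a=\sum_xG_{ax}\partial_x,\qquad \chi_{ab}(t)=G_{ab}+D_aD_bF(t).
\]
The matrix $\chi(t)$ is the Hessian of $\Psi$ at $Kt$. Hence it is positive semidefinite, and
\begin{equation}\label{eq_chi}
\chi_{ab}\ge0,\qquad \E\chi_{ab}=G_{ab},\qquad \partial=m^2\sum_aD_a .
\end{equation}

\subsection{Semiconcavity of the correlator}

\begin{prop}\label{prop_semiconcave}
As a distribution, $\Delta''\le M$, where $M=m^6\big(\sum_x\sqrt{G_{0x}}\big)^2$. Moreover, $M\le Cm^{4-d}$.
\end{prop}

\begin{proof}
Fix $w$ and define
\[
R_{aba'b'}=\E\big[D_aD_bF(t)\;D_{a'}D_{b'}F(t+w\one)\big].
\]
Differentiating \eqref{eq_Delta} twice and integrating by parts once, we obtain
\[
\Delta''(w)=-\frac{m^8}{N}\sum_{a,b,a',b'}R_{aba'b'} .
\]
By \eqref{eq_chi},
\begin{equation}\label{eq_pairing}
R_{aba'b'}=\E\big[\chi_{ab}(t)\chi_{a'b'}(t+w\one)\big]-G_{ab}G_{a'b'}\ge-G_{ab}G_{a'b'} .
\end{equation}
On the other hand, integration by parts on the torus gives
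\[
R_{aba'b'}=\E\big[F(t)\,D_aD_bD_{a'}D_{b'}F(t+w\one)\big].
\]
This expression is symmetric in all four indices. So \eqref{eq_pairing} also holds for the pairing $\{b,a'\},\{b',a\}$. Put $\Gamma_{ab}=\sqrt{G_{ab}}$. The minimum of two positive numbers is at most their geometric mean, so
\[
-R_{aba'b'}\le\Gamma_{ab}\Gamma_{ba'}\Gamma_{a'b'}\Gamma_{b'a}.
\]
Summing, we get $\Delta''\le m^8N^{-1}\tr\Gamma^4$. The symmetric matrix $\Gamma$ has operator norm $\sum_x\Gamma_{0x}$, and $\tr\Gamma^2=\sum_{a,b}G_{ab}=Nm^{-2}$. Hence $\Delta''\le M$.

It remains to bound $M$. The probability measure $m^2G_{0x}$ is the law of a simple random walk stopped at an independent geometric time of mean $2d/m^2$. Therefore $\sum_xm^2G_{0x}(1+m|x|)^{2d}\le C$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_x\sqrt{G_{0x}}\Big)^2\le Cm^{-2}\sum_x(1+m|x|)^{-2d}\le Cm^{-2-d}. \qedhere
\]
\end{proof}

\subsection{Fourier modes}
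Write $F(t)=\sum_{n\in\Z^\Lambda}\widehat F(n)e^{2\pi i\langle n,t\rangle}$. For $k\in\Z\setminus\{0\}$ and $j\in\{0,1,2\}$, set
\[
I_j(k)=\frac1N\sum_{n:\,\langle n,\one\rangle=k}\|2\pi Gn\|^{2j}\,|\widehat F(n)|^2 .
\]
By \eqref{eq_Delta}, the Fourier coefficients of $\Delta$ satisfy
\begin{equation}\label{eq_modes}
\widehat\Delta(k)=(2\pi k)^2I_0(k),\qquad \Delta(0)=\sum_{k\ne0}\widehat\Delta(k).
\end{equation}
We also use the orthogonal projections
\[
\Pi_kg(t)=\int_0^1g(t+w\one)e^{-2\pi ikw}dw ,
\]
which keep the modes with $\langle n,\one\rangle=k$.

\begin{prop}\label{prop_moments}
For every $k\ne0$, we have $I_1(k)\le(2\pi k)^{-2}$ and $I_2(k)\le G_{00}/m^2$.
\end{prop}

\begin{proof}
Let $\overline\chi=\Pi_0\chi$. This matrix is positive semidefinite and has nonnegative entries. We have $m^2\sum_b\chi_{ab}=1+\partial D_aF$ and $\Pi_0\partial=0$. So every row sum of $\overline\chi$ equals $m^{-2}$, and its operator norm is $m^{-2}$. Positivity of $\chi_{ab}$ gives
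\[
|\Pi_kD_aD_bF|=|\Pi_k\chi_{ab}|\le\overline\chi_{ab}.
\]
Summing over $b$, we find $2\pi|k|\,|\Pi_kD_aF|=|\Pi_k\partial D_aF|\le1$. By Parseval's identity,
\[
NI_1(k)=\sum_a\E|\Pi_kD_aF|^2\le\frac{N}{(2\pi k)^2}
\]
and
\[
NI_2(k)=\sum_{a,b}\E|\Pi_kD_aD_bF|^2\le\E\tr\overline\chi^{\,2}\le m^{-2}\,\E\tr\overline\chi=\frac{NG_{00}}{m^2}. \qedhere
\]
\end{proof}

\begin{cor}\label{cor_modes}
Let $b_k=\min\{\|Gn\|^2:n\in\Z^\Lambda,\ \langle n,\one\rangle=k\}$. For every $k\neq0$,
\begin{equation}
\widehat\Delta(k)\le\frac1{4\pi^2}\min\Big\{\frac{M}{k^2},\frac1{b_k}\Big\}.
\end{equation}
\end{cor}

\begin{proof}
By Proposition \ref{prop_semiconcave}, $M-\Delta''$ is a nonnegative measure of mass $M$ on $\R/\Z$. Its $k$-th Fourier coefficient is $(2\pi k)^2\widehat\Delta(k)$, which is therefore at most $M$. For the second bound, combine $4\pi^2b_kI_0(k)\le I_1(k)$ with \eqref{eq_modes} and Proposition \ref{prop_moments}.
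\end{proof}

\section{Bounds for general potentials}

\subsection{Upper bound}
In four dimensions, Proposition \ref{prop_semiconcave} only gives $M\le C$. The logarithm comes from the fact that the frequencies $n$ are integer vectors.

\begin{prop}\label{prop_integer}
If $d=4$, then $b_k\ge c\,|k|\log(1/m)$ for every $k\neq0$.
\end{prop}

This proposition is proved in Section \ref{sec_integer}.

\begin{proof}[Proof of Theorem \ref{thm_general}(1)]
The bound on $\Delta''$ is Proposition \ref{prop_semiconcave}. Summing the first bound of Corollary \ref{cor_modes} over $k$ gives $\Delta(0)\le M/12\le Cm^{4-d}$.

Let $d=4$ and $\ell=\log(1/m)\ge\log4$. Corollary \ref{cor_modes} and Proposition \ref{prop_integer} give
\[
\Delta(0)\le C\sum_{k\ge1}\min\Big\{\frac1{k^2},\frac1{k\ell}\Big\}\le\frac{C\log\ell}{\ell}. \qedhere
\]
\end{proof}

\subsection{Lower bound}
A single site cannot follow the springs at constant speed. We turn this local fact into a bound on the total force.

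\begin{proof}[Proof of Theorem \ref{thm_general}(2)]
By \eqref{eq_gradient}, $u_a=D_aF$. Put $\overline u=\Pi_0u$ and $\widetilde u=u-\overline u$, and let
\[
\varepsilon^2=\frac1N\,\E\|\widetilde u\|^2=\sum_{k\ne0}I_1(k).
\]
The Cauchy--Schwarz inequality gives $I_1(k)^2\le I_0(k)I_2(k)$. By \eqref{eq_modes} and Proposition \ref{prop_moments},
\begin{equation}\label{eq_lower}
\Delta(0)\ge\frac{m^2}{G_{00}}\sum_{k\ne0}(2\pi k)^2I_1(k)^2\ge\frac{12\,\varepsilon^4m^2}{G_{00}}.
\end{equation}
The last step uses Cauchy--Schwarz again, with $\sum_{k\ne0}(2\pi k)^{-2}=1/12$.

To bound $\varepsilon$, let $g_x(t)=V'(t_x+\overline u_x(t))$. The function $\overline u$ is invariant under $t\mapsto t+w\one$. Therefore $\Pi_0g_x=0$ and $\E g_x^2=\int_0^1V'^2$.

The minimizer satisfies $(Ku)_x=-V'(t_x+u_x)$. Hence $g=-Ku+h$, where $|h_x|\le\|V''\|_\infty|\widetilde u_x|$. Applying $1-\Pi_0$ gives $g=-K\widetilde u+(1-\Pi_0)h$. Since $K$ has operator norm at most $4d+1$,
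\[
\Big(\int_0^1V'^2\Big)^{1/2}\le\big(4d+1+\|V''\|_\infty\big)\,\varepsilon .
\]
Together with \eqref{eq_lower}, this proves the claim. Finally, $G_{00}\asymp1/m$ for $d=1$ and $G_{00}\asymp\log(1/m)$ for $d=2$.
\end{proof}

\section{The fixed point and its avalanches}
We return to $\beta=\infty$ and $V=V_\lambda$.

\subsection{Shape and amplitude}
The next lemma uses the exchange argument of Lyons, Peres and Schramm \cite{LPS03}.

\begin{lemma}\label{lemma_size}
The massive spanning forest satisfies
\[
\mu^2\,\E|T_0|\ge\frac{1}{16\sum_x(Q^{-1})_{0x}^2}.
\]
\end{lemma}

\begin{proof}
Under $\PP_y$, let $X$ and $X'$ be independent network walks started at $0$ and $y$ and run until they die. By Wilson's algorithm,
\[
\E|T_0|=\sum_y\PP_y\big(X'\text{ meets }\LE(X)\big).
\]
The expected number of visits to $z$ by a walk from $x$ is $g(x,z)=Q_{00}(Q^{-1})_{xz}$. The row sums of $g$ equal $\kappa=Q_{00}/\mu$.

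Suppose that $X_i=X'_j\in\Lambda$, and let $(\gamma_0,\gamma_1,\dots)$ be the loop erasure of $(X_0,\dots,X_i)$. Let $\iota$ be the least index such that $X$ visits $\gamma_\iota$ at or after time $i$. Define $\iota'$ in the same way, using the visits of $X'$ at or after time $j$. Call the pair $(i,j)$ good if $\iota'\le\iota$.

The vertices $\gamma_0,\dots,\gamma_\iota$ belong to $\LE(X)$. So if a good pair exists, then $X'$ meets $\LE(X)$. Given the two pasts, the two futures are independent and identically distributed. Hence each intersection pair is good with conditional probability at least $\frac12$.

Let $Z$ be the number of good pairs. Then
\[
\sum_y\E_yZ\ge\frac12\sum_{y,z}g(0,z)g(y,z)=\frac{\kappa^2}{2}.
\]
For a walk from $x$, the expected product of the numbers of visits to $z$ and $z'$ is at most $(g(x,z)+g(x,z'))g(z,z')$. Bounding $Z$ by the number of all intersection pairs, we get
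\[
\sum_y\E_yZ^2\le\sum_{z,z'}\big(g(0,z)+g(0,z')\big)\,2\kappa\,g(z,z')^2=4\kappa^2\sum_zg(0,z)^2 .
\]
The Cauchy--Schwarz inequality for the measure $\sum_y\PP_y$ now gives
\[
\E|T_0|\ge\sum_y\PP_y(Z>0)\ge\frac{\kappa^2}{16\sum_zg(0,z)^2},
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fixed}]
Given the forest, the terms in Corollary \ref{cor_force} are independent and centered. For $0\le w\le1$,
\[
\int_0^1\sigma(z)\sigma(z+w)\,dz=\sum_{k\neq0}\frac{e^{2\pi ikw}}{(2\pi k)^2}=\frac12\Big(\frac16-w(1-w)\Big).
\]
Thus \eqref{eq_parabola} holds with
\[
A=\frac{\mu^2}{N}\,\E\sum_T|T|^2=\mu^2\,\E|T_0| .
\]
Since $Q^{-1}=G+\lambda^{-1}$, we have $\sum_x(Q^{-1})_{0x}^2\le2B+2\lambda^{-2}$. Lemma \ref{lemma_size} gives the lower bound in \eqref{eq_amplitude}.

For the upper bound, Corollary \ref{cor_modes} gives $A=4\pi^2\widehat\Delta(1)\le\min\{M,1/b_1\}$. For $d\le3$ we use $M\le Cm^{4-d}$. For $d=4$ we use Proposition \ref{prop_integer}. For $d\ge5$ we use $\|Gn\|\ge\|n\|/(4d+1)$, which gives $b_1\ge c$. In each case $A\le C/B$ by \eqref{eq_bubble}.
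\end{proof}

\subsection{Avalanche exponent}
Let $d=3$ and $\lambda=\infty$, so that $Q=K$ and $\mu=m^2$. By Theorem \ref{thm_correspondence} and translation invariance,
\begin{equation}\label{eq_count}
\mathcal N(S)=\E\big[\,|T_0|^{-1};\ |T_0|\ge S\,\big].
\end{equation}
Closely related trees describe waves in the Abelian sandpile, where the exponent $4/3$ was predicted in \cite{KLGP00}. We give a direct proof of the bounds that we need.

The root of $T_0$ is uniform in $T_0$. By Wilson's algorithm, it is also the last site of a walk from $0$. Hence
\begin{equation}\label{eq_root}
\E\big[\,|T_0|^{-1};\ y\in T_0\,\big]=\PP(\text{the root of $T_0$ is $y$})=m^2G_{0y}.
\end{equation}
We use the standard estimates $G_{0y}\le C/(1+|y|)$ for all $y$, and $G_{0y}\ge c/(1+|y|)$ for $|y|\le1/m$.

\begin{lemma}\label{lemma_small}
For every $S\ge2$, we have $\PP(|T_0|\le S)\le Cm^2S^{2/3}\log^2S$.
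\end{lemma}

\begin{proof}
Let $r=\lceil S^{1/3}\rceil\ge2$. We may assume that $r\le1/m$, since otherwise the bound is trivial. Let $\gamma$ be the path from $0$ to the root of $T_0$, and let $\rho=\max_{x\in\gamma}|x|$. By \eqref{eq_root},
\begin{equation}\label{eq_radius}
\PP(\rho\le R)\le m^2\sum_{|y|\le R}G_{0y}\le Cm^2(1+R)^2,\qquad R\ge0.
\end{equation}

Condition on $\gamma$. For $1\le i\le p:=\lfloor\rho/(5r)\rfloor$, choose $z_i\in\gamma$ with $|z_i|=5ri$. The boxes $U_i=\{x:|x-z_i|\le2r\}$ are disjoint, and no edge joins two of them. Let $Y_i$ count the sites of $U_i$ that lie on $\gamma$ or are joined to $\gamma$ by forest edges inside $U_i$. Each $Y_i$ is an increasing function of the edge set, and $|T_0|\ge\sum_iY_i$.

Given $\gamma$, the remaining edges form the spanning tree of the network in which $\gamma$ is glued to $\dagger$. Now also glue to $\dagger$ every site outside the boxes. By monotonicity, this makes $\sum_iY_i$ stochastically smaller. In the new network the variables $Y_i$ are independent. By Wilson's algorithm, a site $y\in U_i$ is counted in $Y_i$ with the probability that a walk from $y$ hits $\gamma$ before it dies or leaves $U_i$.

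Choose $x_1,\dots,x_r\in\gamma$ with $|x_j-z_i|=j$. Consider the number of visits to these points made before the walk dies or leaves $U_i$. Since $r\le1/m$, the Green function of this stopped walk is at least $c/r$ between any two points within distance $r$ of $z_i$. So the expected number of visits is at least $c$ when the walk starts within distance $r$ of $z_i$. When it starts at some $x_j$, the expected number is at most
\[
\sum_{j'=1}^r\frac{C}{1+|j-j'|}\le C\log r .
\]
By the strong Markov property, the hitting probability is at least $c/\log r$ for all $|y-z_i|\le r$.

Thus, in the new network, $\E Y_i\ge cr^3/\log r$ and $0\le Y_i\le Cr^3$. Therefore $\E e^{-Y_i/r^3}\le1-c/\log r$. By independence and Markov's inequality,
\[
\PP\big(|T_0|\le r^3\mid\gamma\big)\le e^{1-cp/\log r}\le Ce^{-c\rho/(r\log r)}.
\]
Averaging over $\gamma$ with the help of \eqref{eq_radius} gives the bound $Cm^2r^2\log^2r$.
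\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_avalanche}(2)]
By \eqref{eq_count} and Lemma \ref{lemma_small},
\[
\mathcal N(S)\le\sum_{j\ge0}\frac{\PP(|T_0|\le2^{j+1}S)}{2^jS}\le Cm^2S^{-1/3}\log^2S .
\]
For the lower bound, let $1\le r\le1/(4m)$ and sum \eqref{eq_root} over $|y|\le r$. This gives
\[
cm^2r^2\le\E\,\frac{\#\{y\in T_0:|y|\le r\}}{|T_0|}\le\PP(|T_0|\le S)+Cr^3\mathcal N(S).
\]
Take $r=C_1S^{1/3}\log S$, with $C_1$ so large that Lemma \ref{lemma_small} bounds $\PP(|T_0|\le S)$ by half of the left side. This choice is allowed when $S\log^3S\le cm^{-3}$ with $c$ small. We conclude that $\mathcal N(S)\ge cm^2/r$.
\end{proof}

\section{Proof of Proposition \ref{prop_integer}}\label{sec_integer}
Let $d=4$, and fix $n\in\Z^\Lambda$ with $\langle n,\one\rangle=k\ne0$. We regard $n$ as a collection of unit charges, with $|n_x|$ charges of sign $\sgn n_x$ at $x$. A single charge has $\|Gn\|^2=B\asymp\log(1/m)$. We must show that adding pairs of opposite charges cannot lower this cost by much.

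Fix a smooth function $\psi:\R^4\to[0,1]$ that equals $1$ on $[-\frac14,\frac14]^4$ and is supported in $(-\frac12,\frac12)^4$. Let $\mathcal R$ be the set of powers of two in $[1,1/m]$. For $r\in\mathcal R$, define $\psi_r(x)=\psi(x/r)$, where $x\in\Lambda$ is represented in $(-L/2,L/2]^4$.

\begin{lemma}\label{lemma_frame}
We have $\sum_{r\in\mathcal R}r^{-4}\|\psi_r*n\|^2\le C\|Gn\|^2$.
\end{lemma}

\begin{proof}
Let $p\in(-\pi,\pi]^4$ be a frequency of $\Lambda$. Summation by parts gives $|\widehat\psi_r(p)|\le Cr^4(1+r\|p\|)^{-4}$. Hence
\[
\sum_{r\in\mathcal R}r^{-4}|\widehat\psi_r(p)|^2\le C\sum_{r\in\mathcal R}\frac{r^4}{(1+r\|p\|)^8}\le\frac{C}{(m^2+\|p\|^2)^2}.
\]
The Fourier multiplier of $G$ is at least $(m^2+\|p\|^2)^{-1}$, so the claim follows from Plancherel's identity.
\end{proof}

Now remove a closest pair of opposite charges, and repeat until all remaining charges have the same sign. Let $\ell_1\le\dots\le\ell_P$ be the sup-distances within the removed pairs. Since $n$ is an integer vector,
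\begin{equation}\label{eq_pairs}
P\le\sum_x|n_x|\le\|n\|^2\le C\|Gn\|^2 .
\end{equation}

\begin{lemma}\label{lemma_scale}
For every $r\in\mathcal R$,
\[
r^{-4}\|\psi_r*n\|^2\ge c|k|-C\sum_{i:\,\ell_i\le r}\frac{\ell_i}{r}.
\]
\end{lemma}

\begin{proof}
Write $n=n'+n''$, where $n''$ consists of the removed pairs with $\ell_i\le r$. Put $a=\psi_r*n'$ and $h=\psi_r*n''$. Translating $\psi_r$ by one lattice step changes it by at most $Cr^3$ in $\ell^1$. Hence
\begin{equation}\label{eq_error}
\sum_z|h_z|\le Cr^3\sum_{i:\,\ell_i\le r}\ell_i .
\end{equation}

The vector $n'$ contains at least $|k|$ charges, and any two of opposite sign are more than $r$ apart. So for each $z$, all the charges that contribute to $a_z$ have the same sign. Therefore $|a_z|$ is at least the number of charges of $n'$ within distance $r/4$ of $z$. Let $W$ be the set of sites $z$ for which this number is positive. Then $|a_z|\ge1$ on $W$, and
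\begin{equation}\label{eq_main}
\sum_{z\in W}|a_z|\ge|k|\,(r/4)^4 .
\end{equation}
For $z\in W$,
\[
(a_z+h_z)^2\ge2|a_z+h_z|-1\ge|a_z|-2|h_z| .
\]
Sum over $z\in W$, and apply \eqref{eq_error} and \eqref{eq_main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_integer}]
Sum Lemma \ref{lemma_scale} over $r\in\mathcal R$. There are at least $\log_2(1/m)$ scales. For each $i$, the sum of $\ell_i/r$ over the powers of two $r\ge\ell_i$ is at most $2$. By Lemma \ref{lemma_frame} and \eqref{eq_pairs},
\[
c|k|\log(1/m)\le C\|Gn\|^2+CP\le C\|Gn\|^2 .
\]
Taking the minimum over $n$ completes the proof.
\end{proof}

\begin{thebibliography}{DEHP24}

\bibitem[BBY19]{BBY19} S. Backman, M. Baker, and C. H. Yuen, \emph{Geometric bijections for regular matroids, zonotopes, and Ehrhart theory}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[BK26]{BK26} G. Ben Arous and P. Kivimae, \emph{Wandering exponents and the free energy of the high-dimensional elastic polymer}, arXiv:2605.05631.

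\bibitem[Cha05]{Cha05} A. Chambolle, \emph{Total variation minimization and a class of binary MRF models}, EMMCVPR 2005, Lecture Notes in Comput. Sci. 3757.

\bibitem[DEHP24]{DEHP24} B. Dembin, D. Elboim, D. Hadas, and R. Peled, \emph{Minimal surfaces in random environment}, arXiv:2401.06768.

\bibitem[dJS18]{dJS18} R. de Jong and F. Shokrieh, \emph{Tropical moments of tropical Jacobians}, arXiv:1810.02639.

\bibitem[DOV22]{DOV22} D. Dauvergne, J. Ortmann, and B. Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022).

\bibitem[Fis86]{Fis86} D. S. Fisher, \emph{Interface fluctuations in disordered systems: $5-\epsilon$ expansion and failure of dimensional reduction}, Phys. Rev. Lett. \textbf{56} (1986).

\bibitem[FLW08]{FLW08} A. A. Fedorenko, P. Le Doussal, and K. J. Wiese, \emph{Field theory conjecture for loop-erased random walks}, J. Stat. Phys. \textbf{133} (2008).

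\bibitem[FM92]{FM92} T. Feder and M. Mihail, \emph{Balanced matroids}, Proc. 24th ACM Symposium on Theory of Computing, 1992.

\bibitem[GL95]{GL95} T. Giamarchi and P. Le Doussal, \emph{Elastic theory of flux lattices in the presence of weak disorder}, Phys. Rev. B \textbf{52} (1995).

\bibitem[GS20]{GS20} C. Garban and A. Sep\'ulveda, \emph{Statistical reconstruction of the Gaussian free field and KT transition}, arXiv:2002.12284.

\bibitem[Hoc01]{Hoc01} D. S. Hochbaum, \emph{An efficient algorithm for image segmentation, Markov random fields and related problems}, J. ACM \textbf{48} (2001).

\bibitem[KLGP00]{KLGP00} D. V. Ktitarev, S. L\"ubeck, P. Grassberger, and V. B. Priezzhev, \emph{Scaling of waves in the Bak--Tang--Wiesenfeld sandpile model}, Phys. Rev. E \textbf{61} (2000).

\bibitem[LeD06]{LeD06} P. Le Doussal, \emph{Finite temperature functional RG, droplets and decaying Burgers turbulence}, Europhys. Lett. \textbf{76} (2006).

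\bibitem[LMW09]{LMW09} P. Le Doussal, A. A. Middleton, and K. J. Wiese, \emph{Statistics of static avalanches in a random pinning landscape}, Phys. Rev. E \textbf{79} (2009).

\bibitem[LP16]{LP16} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem[LPS03]{LPS03} R. Lyons, Y. Peres, and O. Schramm, \emph{Markov chain intersections and the loop-erased walk}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{39} (2003).

\bibitem[LWC04]{LWC04} P. Le Doussal, K. J. Wiese, and P. Chauve, \emph{Functional renormalization group and the field theory of disordered elastic systems}, Phys. Rev. E \textbf{69} (2004).

\bibitem[MLW07]{MLW07} A. A. Middleton, P. Le Doussal, and K. J. Wiese, \emph{Measuring functional renormalization group fixed-point functions for pinned manifolds}, Phys. Rev. Lett. \textbf{98} (2007).

\bibitem[NF93]{NF93} O. Narayan and D. S. Fisher, \emph{Threshold critical dynamics of driven interfaces in random media}, Phys. Rev. B \textbf{48} (1993).

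\bibitem[NM94]{NM94} O. Narayan and A. A. Middleton, \emph{Avalanches and the renormalization group for pinned charge-density waves}, Phys. Rev. B \textbf{49} (1994).

\bibitem[She74]{She74} G. C. Shephard, \emph{Combinatorial properties of associated zonotopes}, Canad. J. Math. \textbf{26} (1974).

\bibitem[SKSR09]{SKSR09} K. Schwarz, A. Karrenbauer, G. Schehr, and H. Rieger, \emph{Domain walls and chaos in the disordered SOS model}, arXiv:0905.4816.

\bibitem[SVBO88]{SVBO88} U. Schulz, J. Villain, E. Br\'ezin, and H. Orland, \emph{Thermal fluctuations in some random field models}, J. Stat. Phys. \textbf{51} (1988).

\bibitem[Wie22]{Wie22} K. J. Wiese, \emph{Theory and experiments for disordered elastic manifolds, depinning, avalanches, and sandpiles}, Rep. Prog. Phys. \textbf{85} (2022).

\bibitem[Wil96]{Wil96} D. B. Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on Theory of Computing, 1996.

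\bibitem[Wu23]{Wu23} X. Wu, \emph{The KPZ equation and the directed landscape}, arXiv:2301.00547.

\bibitem[Zha25]{Zha25} X. Zhang, \emph{Convergence from the log-gamma polymer to the directed landscape}, arXiv preprint, May 2025.

\end{thebibliography}
\end{document}
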